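\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\F{\mathbb F}\def\PP{\mathbb P}
\def\cA{\mathcal A}\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cI{\mathcal I}\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cO{\mathcal O}
\def\cU{\mathcal U}\def\cX{\mathcal X}\def\cY{\mathcal Y}
\def\Vh{\widehat{\mathcal V}}\def\Vt{\widetilde{\mathcal V}}
\def\db{\overline\partial}\def\lra{\longrightarrow}
\def\ja{\langle a\rangle}\def\eps{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\cl}{cl}\DeclareMathOperator{\re}{Re}

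\begin{document}

\title[Formal-analytic arithmetic threefolds]{Formal-analytic arithmetic threefolds:\\ algebraization and Lefschetz theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish a Diophantine counterpart of the existence theorems of SGA2. Consider a formal scheme over $\Z$ along an arithmetic surface $\cY$, whose complex fibre is continued to a strongly pseudoconcave complex surface. If the resulting Hermitian normal bundle of $\cY$ is arithmetically ample, then these data come from a projective arithmetic threefold, and every vector bundle on them is algebraic. The ampleness threshold is sharp.

We deduce a Lefschetz hyperplane theorem for the \'etale fundamental groups of arithmetic threefolds. In particular, almost all plane curves of given degree over $\Z$ are simply connected schemes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
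\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{} Let $Y$ be an ample divisor in a smooth projective variety $X$ over a field. The Lefschetz theory of \cite{SGA2} has two halves. If $\dim Y\geq1$, formal \emph{sections} of algebraic vector bundles along $Y$ are algebraic. If $\dim Y\geq2$, formal \emph{vector bundles} along $Y$ are themselves algebraic. The second statement is an existence theorem, which produces sections where none were given. Related theorems dispense with $X$ and algebraize an abstract neighbourhood of $Y$ (\cite{Gri66}, \cite{Gie77}) or a pseudoconcave manifold of dimension at least three (\cite{Ros65}, \cite{AS70}). These existence theorems fail for a curve in a surface; see \cite{EH00} on the resulting embedding problem.

The Diophantine criteria of Borel, P\'olya and the Chudnovskys (\cite{Bor94}, \cite{Pol28}, \cite{CC85}) correspond to the first half, and so do their modern forms (\cite{Bos01}, \cite{BC22}, \cite{CDT25}). They all start from a given function or map. In \cite[Chapter 10]{Bos20}, Bost interpreted them as properties of pseudoconcave formal-analytic arithmetic \emph{surfaces}, where the part of $Y$ is played by the spectrum of a ring of integers.

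A curve over a number field has a two-dimensional model over $\Z$. For this reason, Bost suggested in the foreword of \cite{Bos13} that the second half should also have an arithmetic counterpart, concerning formal vector bundles along such a curve. The abstract criterion for the vanishing of connecting maps in \cite[Section 8.4]{Bos20} points in the same direction. To our knowledge, no existence theorem of this kind has been established. In this article we prove one, both for vector bundles and for the ambient space.

\subsection{}\label{defs} A \emph{formal-analytic arithmetic threefold} $\Vt$ consists of the following data:
\begin{enumerate}
\item a noetherian formal scheme $\Vh$ with an invertible ideal of definition $\cI$, such that the scheme $\cY$ defined by $\cI$ is Cohen--Macaulay, projective and flat over $\Z$, of pure relative dimension $1$, with smooth generic fibre;
\item a complex manifold $V$ of pure dimension $2$, containing the compact Riemann surface $Y:=\cY(\C)$ as a complex submanifold;
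\item compatible isomorphisms $(n\cY)_\C^{\rm an}\simeq nY$ for $n\geq1$, where $n\cY$ and $nY$ are the thickenings defined by the $n$-th powers of the ideals of $\cY$ and $Y$.
\end{enumerate}
We write $\cL:=\cI^{-1}$, $L:=\cO_V(Y)$, $\cN:=\cL_{|\cY}$, and we denote by $s$ the canonical sections of $\cL$ and $L$. A \emph{vector bundle} on $\Vt$ is a vector bundle $\cE$ on $\Vh$, together with a holomorphic vector bundle $E$ on $V$ and compatible isomorphisms $(\cE_{|n\cY})_\C^{\rm an}\simeq E_{|nY}$.

We call $\Vt$ \emph{pseudoconcave} if $L$ carries a $C^\infty$ Hermitian metric $|.|$ with the following properties.

\smallskip
$\mathbf{PC_1:}$ \emph{The curvature form $\omega:=i\Theta(L)$ is positive on $V$.}

$\mathbf{PC_2:}$ \emph{The function $|s|$ is a proper map from $V$ to $[0,1[$.}

$\mathbf{PC_3:}$ \emph{The Hermitian line bundle $(\cN,|.|)$ is arithmetically ample. This means that $\cN$ is ample and that, for some $\eta>0$ and all large $k$, the space $\Gamma(\cY,\cN^{\otimes k})_\Q$ is spanned by integral sections of sup norm at most $e^{-\eta k}$.}
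\smallskip

For an ample $\cN$ and a metric invariant under conjugation, Zhang's theorem \cite{Zha95} shows that $\mathbf{PC_3}$ amounts to the positivity of the heights of the components of $\cY$ and of all horizontal curves in $\cY$. It is the analogue of the positivity of the capacitary normal bundle in \cite[Chapter 10]{Bos20}.

\begin{theorem}\label{main}
Let $\Vt$ be a pseudoconcave formal-analytic arithmetic threefold.

1) There exists a scheme $\cX$, projective and flat over $\Z$, with $\cX_\C$ normal of pure dimension $2$, which contains $\cY$ as an ample Cartier divisor and whose completion along $\cY$ is $\Vh$. The induced identification over $\C$ extends to an open immersion $j:V\to\cX(\C)$.

2) Every vector bundle on $\Vt$ is the restriction of a coherent sheaf on $\cX$, locally free along $\cY$ and on $j(V)$. Every morphism between such bundles is algebraic on a Zariski neighbourhood of $\cY$.
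\end{theorem}

Thus a condition of arithmetic size on the normal bundle forces the existence of meromorphic functions on the complex surface $V$. Both parts become false if $\mathbf{PC_3}$ is only required after multiplying the metric by $e^{-\eps}$, however small $\eps>0$ is. Conversely, every algebraic $\Vh$ as in 1) is the formal part of a pseudoconcave $\Vt$ (Section \ref{examples}).

As in Borel's theorem, our hypotheses involve integrality over $\Z$. We do not prove the particular conjecture on $D$-group schemes stated in \cite{Bos13}, which is of Schneider--Lang type.

\subsection{} Ihara \cite{Iha94}, Bost \cite{Bos99}, and Bost and Charles \cite{BC22} have proved arithmetic Lefschetz theorems for a horizontal curve in an arithmetic surface. They assert that a map of \'etale fundamental groups is onto, or has an image of finite index. One dimension higher, Theorem \ref{main} yields isomorphisms.

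\begin{theorem}\label{lef}
Let $\cX$ be a connected scheme, projective and flat over $\Z$ of pure relative dimension $2$. Assume that $\cX_\Q$ is smooth and that the local rings of $\cX$ are complete intersections; both conditions hold if $\cX$ is regular. Let $\cL$ be an ample line bundle on $\cX$, with a Hermitian metric of positive curvature. Let $s$ be a section of $\cL$ whose divisor $\cY$ is flat over $\Z$ with smooth generic fibre, and assume that $(\cL_{|\cY},|.|)$ is arithmetically ample. Define $\Vt$ by the completion of $\cX$ along $\cY$ and by $V:=\{|s|<1\}\subset\cX(\C)$.

1) Theorem \ref{main} holds with this $\cX$. If $\cX$ is regular, then $\Pic\cX\simeq\Pic\Vt$.

2) The scheme $\cY$ is connected and $\pi_1(\cY)\to\pi_1(\cX)$ is onto. A finite \'etale cover of $\cY$ extends to $\cX$ if and only if the associated covering of $Y$ extends to $V$.

3) If $|s|$ has no critical value in $]0,1[$, then $\pi_1(\cY)\to\pi_1(\cX)$ is an isomorphism.
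\end{theorem}

\begin{corollary}\label{dens}
Let $\cX$ be as in Theorem \ref{lef}, and let $\cL$ be ample with $\cL_\Q$ globally generated. Outside a subset of density zero of the lattice $\Gamma(\cX,\cL)$, every section whose divisor $\cY$ is flat over $\Z$ satisfies $\pi_1(\cY)\simeq\pi_1(\cX)$.
\end{corollary}

In particular, for every $d\geq1$, a proportion one of the primitive forms of degree $d$ in $\Z[X_0,X_1,X_2]$ define simply connected schemes, although their generic fibres have genus $(d-1)(d-2)/2$. For plane curves there is an explicit criterion.

\begin{corollary}\label{plane}
Let $K$ be a number field, and let $F\in\cO_K[X_0,X_1,X_2]$ be a form of degree $d\geq1$ whose coefficients generate $\cO_K$. Assume that, for every embedding $\sigma:K\hookrightarrow\C$ and every unit vector $x\in\C^3$,
$$\sum_{i=0}^2|\partial_iF^\sigma(x)|^2>d^2.$$
Then the scheme $\cY=\{F=0\}\subset\PP^2_{\cO_K}$ satisfies $\pi_1(\cY)\simeq\pi_1(\Spec\cO_K)$. When $K=\Q$, it is simply connected.
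\end{corollary}

\subsection{Contents} The obstructions to the existence of sections lie in $H^1(V,E)$, which has infinite dimension. Section \ref{analysis} shows that a class in $H^1(V,E\otimes L^{\otimes a})$ which vanishes on $Y$ may be divided by $s$ with almost no increase of norm, when $|a|$ is large. Estimates of this type are among the hypotheses of the criterion in \cite[Section 8.4]{Bos20}. We obtain them from the concentration of harmonic forms near the boundary of $V$, by the localization familiar from holomorphic Morse inequalities.

In Section \ref{hankel} we assemble the obstructions into an infinite integral matrix, and show that it has finite rank. Here determinants in the manner of \cite{Pol28} replace $\theta$-invariants. Sections \ref{alg} and \ref{lefsec} derive the results stated above, and Section \ref{examples} discusses their sharpness.

\subsection{Notation and conventions} We write $|.|$ for pointwise norms, $\|.\|_\infty$ for sup norms, and $\|.\|$ for $L^2$-norms over $V$. We let $\ja:=1+|a|$. The letters $C$ and $M$ denote constants that may change from line to line; they do not depend on the twisting integers $a,k,n$, nor on the forms and sections being estimated. No compatibility with complex conjugation is required of $V$, $E$ or the metrics.

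\section{The first cohomology of a pseudoconcave complex surface}\label{analysis}

This section is purely analytic. We denote by $V$ a complex surface, by $Y$ a compact smooth curve in $V$, and by $|.|$ a metric on $L=\cO_V(Y)$ satisfying $\mathbf{PC_1}$ and $\mathbf{PC_2}$. We use $\omega$ as K\"ahler form. The sets $V_r:=\{|s|\leq r\}$, $0<r<1$, are compact, and $\varphi:=-\log|s|$ is strictly plurisubharmonic on $V\setminus Y$.

\subsection{Preliminaries}

\begin{lemma}\label{max}
1) In local coordinates $z$ centred at a point of $V\setminus Y$, there is a holomorphic polynomial $q$ such that $q(0)=0$ and $\varphi(z)>\varphi(0)+\re q(z)$ for all small $z\neq0$.

2) A closed analytic subset of $V$ disjoint from $Y$ is discrete. In particular, every connected component of $V$ meets $Y$.
\end{lemma}

\begin{proof}
Assertion 1) is Taylor's formula. On an irreducible component of positive dimension of a set as in 2), $\varphi$ attains a maximum by $\mathbf{PC_2}$. On a curve germ in this component through the maximum, $q$ is zero or open, so $\re q\geq0$ at nearby points $z\neq0$. This contradicts 1).
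\end{proof}

Let $E$ be a Hermitian holomorphic vector bundle on $V$, and let $E_a:=E\otimes L^{\otimes a}$ for $a\in\Z$. For $b<a$, multiplication by $s^{a-b}$ makes $E_b$ a subsheaf of $E_a$. Let $Z_a$ be the Hilbert space of square integrable $(0,1)$-forms on $V$ with values in $E_a$ that are $\db$-closed as currents. Let $B_a$ be the closure in $Z_a$ of $\db C_c^\infty(V,E_a)$. As $|s|<1$, we have $sZ_{a-1}\subset Z_a$ and $sB_{a-1}\subset B_a$.

Dolbeault classes define linear maps
$$\cl_{a,b}:Z_a\lra H^1(V,E_a/E_b),\qquad \rho_a:=\cl_{a,a-1}:Z_a\lra H^1(Y,E_{a|Y}),$$
with finite dimensional targets. They are continuous. Indeed, solving the $\db$-equation by bounded operators on finitely many balls covering $Y$ gives a \v Cech cocycle depending continuously on the form, and the \v Cech coboundaries of $E_a/E_b$, being of finite codimension, are closed. Hence $\cl_{a,b}$ vanishes on $B_a$.

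We denote by $\delta_a:H^0(Y,E_{a|Y})\to H^1(V,E_{a-1})$ the connecting map, and by $\langle.,.\rangle$ the pairing of Serre duality on $Y$.

\subsection{The division theorem}

\begin{theorem}\label{div}
1) For $b<a$, there is a constant $c_{a,b}$ with the following property. For every $f\in Z_a$ such that $\cl_{a,b}(f)=0$, there is $f'\in Z_b$ such that
$$f\equiv s^{a-b}f'\bmod B_a\quad\text{and}\quad\|f'\|\leq c_{a,b}\|f\|.$$
Moreover these constants may be chosen so that
\begin{equation}\label{limsup}
\limsup_{|a|\to\infty}c_{a,a-1}\leq1.
\end{equation}

2) For $f\in Z_a$ and $v\in H^0(Y,\Omega^1_Y\otimes E_{a|Y}^\vee)$, we have $|\langle v,\rho_a(f)\rangle|\leq C\|v\|_\infty\|f\|$.

3) For $u\in H^0(Y,E_{a|Y})$, the class $\delta_a(u)$ has a representative $f\in Z_{a-1}$ such that $\|f\|\leq C\ja^M\|u\|_\infty$.
\end{theorem}

\subsection{Proof of Theorem \ref{div}: I. Two lemmas}
On a compact set, we compute $C^j$-norms in finitely many fixed charts, using fixed frames of $E$ and the powers of \emph{unitary} frames of $L$. A change of charts alters these norms by a factor at most $C\ja^j$. In such frames, $\db$ and its formal adjoint $\vartheta$ have the form $D+aA$, where $D$ and $A$ are independent of $a$ and $A$ has order zero. Consequently the constants in the interior elliptic estimates, for $(\db,\vartheta)$ on $V$ and for $\db$ on $Y$, are polynomial in $\ja$.

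\begin{lemma}\label{conc}
If $h\in Z_a$ is orthogonal to $B_a$, then $h$ is smooth. For every compact $K\subset V$ and all $j,l\geq0$, it satisfies
$\|h\|_{C^j(K)}\leq C_{K,j,l}\,\ja^{-l}\|h\|.$
\end{lemma}

\begin{proof}
We have $\db h=0$ and $\vartheta h=0$, so $h$ is smooth. The curvature term in the Bochner--Kodaira--Nakano inequality \cite[Chapter VII]{Dem12} for $E_a$-valued $(p,q)$-forms is $a(p+q-2)+O(1)$, uniformly on compact sets. For $a<0$, we apply this with $(p,q)=(0,1)$. For $a>0$, we regard a $(0,1)$-form as a $(2,1)$-form with values in $E_a\otimes(\Omega^2_V)^\vee$. In both cases, a smooth $(0,1)$-form $f$ with support in a compact set $K'$ satisfies
$$(|a|-C_{K'})\|f\|^2\leq\|\db f\|^2+\|\vartheta f\|^2.$$
Taking $f=\chi h$, with $\chi$ a cut-off function equal to $1$ on $K$, we get
$\|h\|_{L^2(K)}\leq C\ja^{-1/2}\|h\|_{L^2({\rm supp}\,\chi)}$.
Iteration with nested cut-offs gives $\|h\|_{L^2(K)}\leq C_{K,l}\ja^{-l}\|h\|$ for all $K$ and $l$. The elliptic estimates conclude the proof.
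\end{proof}

Fix a relatively compact open neighbourhood $U$ of $Y$.

\begin{lemma}\label{ext}
Let $g_0$ be a smooth section of $E_a$ over $Y$, and $h$ a smooth $E_a$-valued $(0,1)$-form on $V$ whose pull-back to $Y$ is $\db g_0$. There exists $g\in C^\infty_c(U,E_a)$ such that $g_{|Y}=g_0$ and
$$|h-\db g|\leq C\ja^M\big(\|g_0\|_{C^3}+\|h\|_{C^2(\overline U)}\big)\,|s|\quad\text{on }U.$$
\end{lemma}

\begin{proof}
Cover $Y$ by finitely many bidiscs in $U$, with coordinates $(z_\alpha,w_\alpha)$ in which $Y=\{w_\alpha=0\}$. Choose functions $\chi_\alpha$ with compact support in these bidiscs and with sum $1$ along $Y$. In the frames of the chart $\alpha$, write $g_0=g_{0,\alpha}(z_\alpha)$, and let $g_1:=\sum\chi_\alpha g_{0,\alpha}(z_\alpha)$. At the points of $Y$, the form $h-\db g_1$ vanishes on $TY$, so it equals $b_\alpha(z_\alpha)d\overline w_\alpha$ in the chart $\alpha$. Let
$$g:=g_1+\sum\chi_\alpha\,b_\alpha(z_\alpha)\,\overline w_\alpha.$$
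Then $g_{|Y}=g_0$, and $h-\db g$ vanishes at every point of $Y$. Its $C^1$-norm on $\overline U$ is at most $C\ja^M(\|g_0\|_{C^3}+\|h\|_{C^2})$, and $|s|$ is comparable on $U$ to the distance to $Y$.
\end{proof}

We shall also use that a locally bounded form which is $\db$-closed off $Y$ is $\db$-closed on $V$. Indeed, a cut-off at distance $t$ from $Y$ creates an error of size $O(t^{-1})$ on a set of volume $O(t^2)$. The same remark applies to an equation $\db\gamma=f$ with $\gamma$ and $f$ locally bounded.

\subsection{Proof of Theorem \ref{div}: II. Completion of the proof}
Let $f\in Z_a$ satisfy $\cl_{a,b}(f)=0$. Then $f=s^{a-b}f''+\db g$, where $f''$ is a smooth closed form with values in $E_b$. By ellipticity, $g$ lies locally in the Sobolev space $W^{1,2}$. If $\chi$ is a cut-off function equal to $1$ near $Y$, then $\db(\chi g)\in B_a$ and $f-\db(\chi g)\in s^{a-b}Z_b$. Thus the bounded map $(f',\beta)\mapsto s^{a-b}f'+\beta$ from $Z_b\oplus B_a$ to the Hilbert space $\ker\cl_{a,b}$ is onto. The open mapping theorem provides $c_{a,b}$.

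To prove (\ref{limsup}), let $|a|$ be large and let $\rho_a(f)=0$. Let $h$ be the projection of $f$ on $B_a^\perp$. Then $\|h\|\leq\|f\|$ and $\rho_a(h)=0$, so the pull-back $h_Y$ of $h$ to $Y$ is exact. By the Bochner--Kodaira--Nakano inequality on $Y$, the Dolbeault Laplacian of $E_{a|Y}$ is $\geq1$ on sections if $a\ll0$, and on $(0,1)$-forms if $a\gg0$. In both cases its non-zero spectrum is $\geq1$. Hence there is $g_0$ with $\db g_0=h_Y$ and $\|g_0\|_{L^2(Y)}\leq\|h_Y\|_{L^2(Y)}$. Lemma \ref{conc} and the elliptic estimates give $\|g_0\|_{C^3}\leq C_l\ja^{-l}\|f\|$ for every $l$.

Take $g$ as in Lemma \ref{ext}, and let $f':=(h-\db g)/s$. On $U$ we have $|f'|\leq C\ja^{-1}\|f\|$. Outside $U$ we have $f'=h/s$, and $|s|$ is bounded below. So $f'\in Z_{a-1}$ and $f\equiv sf'\bmod B_a$. For fixed $r<1$, the $L^2$-norm of $f'$ is at most $C_r\ja^{-1}\|f\|$ over $V_r\setminus U$, by Lemma \ref{conc}. It is at most $r^{-1}\|f\|$ over the complement of $U\cup V_r$. Therefore
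$$\|f'\|\leq\big(r^{-1}+C_r\ja^{-1}\big)\|f\|.$$
As $r<1$ is arbitrary, this proves (\ref{limsup}).

For 2), we replace $f$ by its projection $h$ on $B_a^\perp$. The pairing is a fixed multiple of $\int_Yv\wedge h$, and Lemma \ref{conc} bounds $h$ along $Y$.

For 3), we apply Lemma \ref{ext} with $g_0=u$ and $h=0$, noting that $\|u\|_{C^3}\leq C\ja^M\|u\|_\infty$. The form $f:=\db g/s$ lies in $Z_{a-1}$ and satisfies the required bound. If $u_\alpha$ are local holomorphic liftings of $u$, the locally bounded sections $(g-u_\alpha)/s$ are primitives of $f$. So $\pm f$ represents $\delta_a(u)$. \qed

\subsection{A Schwarz lemma. Convergence of formal sections}
Let $m\geq1$ be such that $H^0(Y,E_{-n|Y})=0$ for all $n\geq m$.

\begin{corollary}\label{schwarz}
For every $\eps>0$, there is a constant $C$ with the following property. If $n>m$ and $f\in Z_{-m}$ satisfies $\cl_{-m,-n}(f)=0$, then there is $f_n\in Z_{-n}$ such that
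$$f\equiv s^{n-m}f_n\bmod B_{-m}\quad\text{and}\quad\|f_n\|\leq Ce^{\eps n}\|f\|.$$
\end{corollary}

\begin{proof}
Let $f_m:=f$, and suppose that $f\equiv s^{j-m}f_j$ with $m\leq j<n$. By the choice of $m$, the map $H^1(V,E_{-j}/E_{-n})\to H^1(V,E_{-m}/E_{-n})$ is injective. So $\cl_{-j,-n}(f_j)=0$, and in particular $\rho_{-j}(f_j)=0$. Theorem \ref{div} provides $f_{j+1}$, and (\ref{limsup}) bounds the product of the constants.
\end{proof}

The next proposition is an instance of the formal principle (compare \cite{Hir81}). The estimate (\ref{AV}) in its proof is a form of the separation theorem of \cite{AV65}.

\begin{proposition}\label{conv}
The map $H^0(V,E)\to\varprojlim_nH^0(V,E/E_{-n})$ is bijective.
\end{proposition}

\begin{proof}
Injectivity follows from Lemma \ref{max}, 2), by analytic continuation. For surjectivity, we first show that for every $r<1$ there is $r'<1$ such that
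\begin{equation}\label{AV}
\|\gamma\|_{L^2(V_r)}\leq C\|\db\gamma\|_{L^2(V_{r'})}\quad\text{for all }\gamma\in C^\infty(V,E_{-m}).
\end{equation}

Let $B$ be a small ball centred at a point where $|s|=r$, and let $q$ be as in Lemma \ref{max}. Choose a small holomorphic disc $c:\{|t|\leq1\}\to B\cap\{q=0\}$ with $c^{-1}(0)=\{0\}$. Its boundary lies in $\{|s|<r\}$. The maximum principle on the translates of this disc shows that $\|h\|_{L^2(B')}\leq C\|h\|_{L^2(B\cap V_r)}$ for all holomorphic $h$ on $B$, where $B'$ is a smaller concentric ball. On $B$, any $\gamma$ differs from a holomorphic section by a section of $L^2$-norm at most $C\|\db\gamma\|_{L^2(B)}$. By compactness, there are an open set $\Omega$ and $r'<1$ such that $V_r\subset\Omega\subset V_{r'}$ and
$$\|\gamma\|_{L^2(\Omega)}\leq C\big(\|\gamma\|_{L^2(V_r)}+\|\db\gamma\|_{L^2(V_{r'})}\big).$$
If (\ref{AV}) failed, ellipticity and Rellich's theorem would yield a holomorphic section of $E_{-m}$ over $\Omega$ of norm $1$ on $V_r$. By the choice of $m$, it vanishes to infinite order along $Y$. Every component of $\Omega$ that meets $V_r$ also meets $Y$, since $\varphi$ has no local maximum off $Y$. So this section vanishes on $V_r$, a contradiction.

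Now let $\hat u$ be a formal section. Patching local holomorphic liftings of $\hat u\bmod E_{-m}$, we get $g\in C^\infty_c(V,E)$ with $\db g=s^mf$, where $f\in Z_{-m}$ is smooth. Since $\hat u$ exists to all orders, $\cl_{-m,-n}(f)=0$ for every $n>m$. By Corollary \ref{schwarz}, the forms $s^{n-m}f_n$ tend to $0$ in $L^2(V_r)$ for every $r<1$. Thus $f$ is a limit in $L^2_{\rm loc}$ of forms $\db\gamma_n$, with $\gamma_n\in C_c^\infty(V,E_{-m})$. By (\ref{AV}), $\gamma_n$ converges in $L^2_{\rm loc}$ to a solution of $\db\gamma=f$, which is smooth. The section $g-s^m\gamma$ is holomorphic and agrees with $\hat u$ modulo $E_{-m}$. It equals $\hat u$, as $E_{-m}$ has no non-zero formal section.
\end{proof}

\section{Hankel pairings and the vanishing of connecting maps}\label{hankel}

In this section and the next, $\Vt$ is a pseudoconcave formal-analytic arithmetic threefold and $(\cE,E)$ is a vector bundle on $\Vt$. We let $\cE_a:=\cE\otimes\cL^{\otimes a}$ and $G^i_a:=H^i(\cY,\cE_{a|\cY})$. The arithmetic core of the article is the following statement.

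\begin{theorem}\label{surj}
The restriction map $\Gamma(\Vh,\cE_k)\to G^0_k$ is onto for all large $k$.
\end{theorem}

\subsection{The Hankel pairing}
For $b<a$, the sheaf $\cE_a/\cE_b$ is coherent on the projective $\Z$-scheme $(a-b)\cY$. Its cohomology groups are finitely generated and vanish in degrees $\geq2$. By GAGA, their complexifications are the groups $H^i(V,E_a/E_b)$.

Let $\omega_\cY$ be the relative dualizing sheaf of $\cY$. It is flat over $\Z$, has a trace map $H^1(\cY,\omega_\cY)\to\Z$, and induces Serre duality on each fibre \cite{Con00}. By Serre's vanishing theorem over $\Z$, we may fix $m\geq1$ such that $G^1_n=0$ and $H^1(\cY,\omega_\cY\otimes\cE_{-n}^\vee)=0$ for all $n\geq m$. By duality, $H^0(\cY_{\F_p},\cE_{-n})=0$ for every prime $p$. Hence
\begin{equation}\label{m}
G^1_n=0,\quad G^0_{-n}=0,\quad\text{and }G^1_{-n}\text{ is torsion free,}\qquad\text{for all }n\geq m.
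\end{equation}

The maps $H^1(\cE_{k-1}/\cE_{-m})\to H^1(\cE_k/\cE_{-m})$ are onto for $k\geq m$. As these groups are finitely generated, we may fix $k_1\geq m$ such that the maps are bijective for $k>k_1$. We define
$$P_k:=H^0(\cE_k/\cE_{-m})\quad(k\geq-m),\qquad Q_n:=\Hom\big(H^1(\cE_{-m}/\cE_{-n-1}),\Z\big)\quad(n\geq m-1).$$
By (\ref{m}), the groups $H^1(\cE_{-m}/\cE_{-n-1})$ are free. The $P_k$ and the $Q_n$ form increasing sequences of free $\Z$-modules, of ranks $O(k^2)$ and $O(n^2)$, and
$$P_k/P_{k-1}=G^0_k\quad(k>k_1),\qquad Q_n/Q_{n-1}=\Hom(G^1_{-n},\Z)\quad(n\geq m).$$
Let $P$ and $Q$ be their unions. The connecting maps $P_k\to H^1(\cE_{-m}/\cE_{-n-1})$ define a homomorphism
$$\Phi:P\lra\Hom(Q,\Z)=\varprojlim_nH^1(\cE_{-m}/\cE_{-n}).$$
An element of $P_k$ is killed by $\Phi$ if and only if it lifts to every $H^0(\cE_k/\cE_{-n})$. These liftings are unique, by (\ref{m}). Therefore
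\begin{equation}\label{kernel}
\Gamma(\Vh,\cE_k)=\ker\Phi_{|P_k}.
\end{equation}
Similarly, the maps $\cl_{-m,-n}$ define a map $\cl:Z_{-m}\to\Hom(Q,\C)$. For $\xi\in\Hom(Q,\C)$ and $v\in Q_\C$, we denote their pairing by $v(\xi)$.

\subsection{Archimedean estimates}

\begin{lemma}\label{est}
For every $\eps>0$, there is a constant $C$ with the following properties.

1) Let $k>k_1$, and let $u\in P_k$ have image $\bar u$ in $G^0_k$. There exist $u'\in u+P_{k-1,\C}$ and $f\in Z_{-m}$ such that $\Phi(u')=\cl f$ and $\|f\|\leq Ce^{\eps k}\|\bar u\|_\infty$.

2) Let $n\geq m$, and let $v\in Q_n$ restrict on $G^1_{-n}$ to $\langle\bar v,.\rangle$, with $\bar v\in H^0(Y,\Omega^1_Y\otimes E_{-n|Y}^\vee)$. There exists $v'\in v+Q_{n-1,\C}$ such that $|v'(\cl f)|\leq Ce^{\eps n}\|\bar v\|_\infty\|f\|$ for all $f\in Z_{-m}$.
\end{lemma}

\begin{proof}
1) Represent $\delta_k(\bar u)$ by $f_{k-1}\in Z_{k-1}$ as in Theorem \ref{div}, 3). Since $\rho_a=0$ for $a\geq m$, we may divide by $s$ repeatedly, down to some $f_{k_1}\in Z_{k_1}$. By (\ref{limsup}), we have $\|f_{k_1}\|\leq Ce^{\eps k}\|\bar u\|_\infty$. The form $sf_{k-1}$ is exact, so $\cl_{k,-m}(s^{k-k_1}f_{k_1})=0$. By the choice of $k_1$, it follows that $\cl_{k_1,-m}(f_{k_1})=0$. One more application of Theorem \ref{div}, with the fixed constant $c_{k_1,-m}$, gives $f\in Z_{-m}$ with the required bound and with $f_{k-1}\equiv s^{k-1+m}f\bmod B_{k-1}$.

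For every $n>m$, the classes $\Phi(u)$ and $\cl f$ have the same image in $H^1(V,E_{k-1}/E_{-n})$, namely that of $\delta_k(\bar u)$. So their difference in $H^1(V,E_{-m}/E_{-n})$ comes from $P_{k-1,\C}$. Its preimages form a decreasing sequence of non-empty affine subspaces of the finite dimensional space $P_{k-1,\C}$. These have a common point $u''$, and we let $u':=u-u''$.

2) Let $Z'\subset Z_{-m}$ be the common kernel of the linear forms $w\circ\cl$, $w\in Q_{n-1,\C}$. It is $\ker\cl_{-m,-n}$, or all of $Z_{-m}$ if $n=m$. For $f\in Z'$, take $f_n$ as in Corollary \ref{schwarz} (with $f_m=f$). Then $v(\cl f)=\langle\bar v,\rho_{-n}(f_n)\rangle$. By Theorem \ref{div}, 2), the restriction of $v\circ\cl$ to $Z'$ has norm at most $Ce^{\eps n}\|\bar v\|_\infty$. Extend it to $Z_{-m}$ with the same norm. The extension differs from $v\circ\cl$ by a linear form vanishing on $Z'$, that is, by $w\circ\cl$ for some $w\in Q_{n-1,\C}$.
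\end{proof}

\subsection{A determinant lemma}

\begin{lemma}\label{det}
Let $b=(b_{ij})_{i,j\geq1}$ be a matrix with integer entries. Assume that there are lower triangular complex matrices $\alpha$ and $\beta$, with diagonal entries $1$, such that $b':=\alpha\,b\,{}^t\!\beta$ satisfies $|b'_{ij}|\leq Ce^{-c\sqrt i}$ for some $c>0$. Then $b$ has finite rank.
\end{lemma}

\begin{proof}
Suppose that the rank of $b$ is at least $r$. Let $I$ consist of the first $r$ indices $i$ such that the $i$-th row is not a combination of earlier rows. Let $J$ consist of the $r$ indices selected in the same way among the columns of the submatrix $b_I$ formed by these rows. Then $\det b_{IJ}$ is a non-zero integer.

Any row preceding a row $i\in I$ is a combination of the rows indexed by elements of $I$ smaller than $i$. So $(\alpha b)_I$ is the product of $b_I$ by a unipotent triangular $r\times r$ matrix. The same argument applies to the columns of $b_I$. Hence $\det b'_{IJ}=\det b_{IJ}$, and
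$$1\leq r!\,C^r\exp\Big(-c\sum_{i=1}^r\sqrt i\Big).$$
This is false for large $r$.
\end{proof}

\subsection{Proof of Theorem \ref{surj}}
Let $\cG$ be $\cE_{|\cY}$ or $\omega_\cY\otimes\cE_{|\cY}^\vee$. The graded module $\bigoplus_{k\geq0}\Gamma(\cY,\cG\otimes\cN^{\otimes k})$ is finitely generated over $\bigoplus_{k\geq0}\Gamma(\cY,\cN^{\otimes k})$. By $\mathbf{PC_3}$, its component of degree $k$ is therefore spanned over $\Q$ by integral sections of sup norm at most $Ce^{-\eta k}$.

We build a basis $(u_i)$ of $P_\Q$, made of elements of $P$. We start with a basis of $P_{k_1}$. Then, for $k=k_1+1,k_1+2,\dots$, we add liftings to $P_k$ of a basis of $G^0_{k,\Q}$ made of such small sections. In the same way we build a basis $(v_j)$ of $Q_\Q$, made of elements of $Q$. Here we lift to $Q_n$ the integral linear forms on $G^1_{-n}$ defined by small sections of $\omega_\cY\otimes\cE_{|\cY}^\vee\otimes\cN^{\otimes n}$.

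Apply Lemma \ref{est} with $\eps=\eta/2$. If $u_i$ was added at the step $k$, we get $u'_i$ and $f_i$ with $\Phi(u_i')=\cl f_i$ and $\|f_i\|\leq Ce^{-\eta k/2}$. As $i\leq Ck^2$, this gives $\|f_i\|\leq Ce^{-c\sqrt i}$. For the finitely many $u_i\in P_{k_1}$, we let $u'_i:=u_i$; patching local liftings shows that $\Phi(u_i)$ is the class of some $f_i\in Z_{-m}$. Likewise we get elements $v'_j$ such that $|v'_j(\cl f)|\leq C\|f\|$. Thus
$$|v'_j(\Phi(u'_i))|\leq Ce^{-c\sqrt i}.$$
Both changes of bases are unipotent and triangular. By Lemma \ref{det}, the integral matrix $\big(v_j(\Phi(u_i))\big)$ has finite rank.

So $\Phi(P)$ is a subgroup of finite rank of $\Hom(Q,\Z)$. The kernels of its maps to the groups $\Hom(Q_n,\Z)$ are saturated, and decrease to $0$. Hence one of them is $0$, and $\Phi(P)$ is \emph{finitely generated}. Consequently $\Phi(P_k)=\Phi(P_{k-1})$ for all large $k$. For such $k$, every element of $G^0_k=P_k/P_{k-1}$ has a lifting to $P_k$ killed by $\Phi$. We conclude by (\ref{kernel}). \qed

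\section{Algebraization}\label{alg}

We now derive Theorem \ref{main}. The first step follows the classical pattern of \cite[Expos\'e XII]{SGA2}. We let
$$R:=\bigoplus_{k\geq0}\Gamma(\Vh,\cL^{\otimes k}),\qquad M(\cE):=\bigoplus_{k\geq0}\Gamma(\Vh,\cE_k),\qquad\cX:=\Proj R.$$
By (\ref{kernel}), the homogeneous components of $R$ and $M(\cE)$ are free $\Z$-modules of finite rank. By the complex analogue of (\ref{kernel}) and Proposition \ref{conv},
\begin{equation}\label{RC}
\Gamma(\Vh,\cE_k)_\C=H^0(V,E_k).
\end{equation}

\subsection{Proof of Theorem \ref{main}: I. The formal part}\label{formal}
Theorem \ref{surj} and induction on $n$ show that the natural maps
\begin{equation}\label{graded}
R/s^nR\lra\bigoplus_{k\geq0}\Gamma(n\cY,\cL^{\otimes k}),\qquad M(\cE)/s^nM(\cE)\lra\bigoplus_{k\geq0}\Gamma(n\cY,\cE_k)
\end{equation}
are bijective in large degrees. The line bundle $\cL$ is ample on $n\cY$, so the targets are a finitely generated ring and a finitely generated module over it. Taking $n=1$, we see that $R/sR$ is a finitely generated ring (by the Artin--Tate lemma) and that $M(\cE)/sM(\cE)$ is a finite module over it. By induction on the degree, $R$ is a finitely generated ring and $M(\cE)$ is a finite $R$-module. Hence $\cX$ is projective and flat over $\Z$.

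The maps (\ref{graded}) identify $\Proj(R/s^nR)$ with $n\cY$. At each point of $\cY$, for $k$ large, some elements of $R_k$ and $R_{k+1}$ do not vanish. Off $\cY$, the element $s\in R_1$ does not vanish. So $\cO_\cX(1)$ is invertible and ample. As $s$ is not a zero divisor in $R$, its divisor is $\cY$, and the completion of $\cX$ along $\cY$ is $\Vh$. By (\ref{graded}) again, $M(\cE)$ defines a coherent sheaf $\cF_0$ on $\cX$ with completion $\cE$. In particular, $\cF_0$ is locally free along $\cY$.

\subsection{Proof of Theorem \ref{main}: II. The open immersion}
Let $X:=\cX(\C)$. By (\ref{RC}), $R_\C$ is a product of graded domains, indexed by the finitely many connected components $V'$ of $V$. The corresponding component $X'$ of $X$ contains the non-empty curve $Y\cap V'$, along which it is smooth of dimension $2$. The coordinate ring of $X'\setminus Y$ consists of the meromorphic functions on $V'$ that are holomorphic off $Y$. This ring is integrally closed, by Riemann's extension theorem. So $X$ is a normal surface.

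The sections in $R_\C$ have no common zero on $V$, and define a holomorphic map $j:V\to X$. It satisfies $j^{-1}(Y)=Y$ and induces the given identification on each $nY$. So $j$ is a local isomorphism at the points of $Y$, and its fibres over $Y$ are single points. Its other fibres are discrete by Lemma \ref{max}. Hence $j$ is open. An injective holomorphic map from a manifold to a normal space of the same dimension is an open immersion (see \cite{GR84} for both facts). It therefore remains to prove that $j$ is injective.

Suppose that $j(x)=j(y)$ with $x\neq y$. As $j$ is open with discrete fibres, the closed analytic subset $V\times_XV$ of $V\times V$ has an irreducible component $D$ of dimension $2$ through $(x,y)$. Near $Y\times V$ and $V\times Y$, the fibre product is the diagonal. Hence $D\subset(V\setminus Y)^2$. By $\mathbf{PC_2}$, the function $\min(\varphi(x),\varphi(y))$ attains a maximum on $D$, at some point $(x_0,y_0)$.

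Let $q_1$ and $q_2$ be the polynomials of Lemma \ref{max} at $x_0$ and $y_0$. The equation $q_1(x)=q_2(y)$ holds on some curve germ in $D$ through $(x_0,y_0)$. This germ contains points $(x,y)\neq(x_0,y_0)$, arbitrarily close to $(x_0,y_0)$, where $\re q_1(x)=\re q_2(y)\geq0$. The fibres of $j$ being discrete, we have both $x\neq x_0$ and $y\neq y_0$. Then $\varphi(x)>\varphi(x_0)$ and $\varphi(y)>\varphi(y_0)$, a contradiction. This proves 1).

\subsection{Proof of Theorem \ref{main}: III. Vector bundles}
Let $\cF$ be the bidual of $\cF_0$. It agrees with $\cF_0$ near $\cY$. Being reflexive, $\cF_\C$ is locally free on the smooth locus of $X$, which contains $j(V)$. By (\ref{RC}), evaluation of sections defines a map $j^*\cF_0\to E$, and hence a map $j^*\cF\to E$ of vector bundles. It induces the given isomorphisms along $Y$. The zero set of its determinant is empty or a curve, and avoids $Y$. So it is empty, by Lemma \ref{max}.

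Finally, let $\cG$ be any coherent sheaf on $\cX$ with completion $\cE$. The map $\bigoplus_{k\geq0}\Gamma(\cX,\cG(k))\to M(\cE)$ defines a morphism $\cG\to\cF_0$. It is an isomorphism after completion, hence on a Zariski neighbourhood of $\cY$. A formal section of $\cE$ is an element of $M(\cE)$ of degree $0$, so it is a section of $\cG$ on this neighbourhood. Applied to sheaves of homomorphisms, this proves the last assertion of 2). \qed

\section{Lefschetz theorems}\label{lefsec}

\subsection{Proof of Theorem \ref{lef}}
The data $\Vt$ clearly satisfy the conditions of \ref{defs}. Let $\cF$ be a vector bundle on $\cX$. The fibres of $\cX$ are Cohen--Macaulay surfaces. As in the proof of (\ref{m}), duality and Serre's vanishing theorem give $H^i(\cX,\cF\otimes\cL^{\otimes-n})=0$ for $i\leq1$ and $n$ large. Hence
\begin{equation}\label{Lef}
\Gamma(\cX,\cF)=\Gamma(n\cY,\cF)=\Gamma(\Vh,\widehat\cF)\quad\text{for $n$ large.}
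\end{equation}
In particular $R=\bigoplus_{k\geq0}\Gamma(\cX,\cL^{\otimes k})$, so $\Proj R=\cX$ and $j$ is the inclusion. If $\cX$ is regular, reflexive sheaves of rank one on $\cX$ are invertible, so $\Pic\cX\to\Pic\Vt$ is onto. It is injective by (\ref{Lef}). This proves 1).

Apply (\ref{Lef}) to the algebra of a finite \'etale cover of $\cX$. Comparing idempotents, we see that the cover is connected if and only if its restriction to $\cY$ is. So $\cY$ is connected and $\pi_1(\cY)\to\pi_1(\cX)$ is onto.

Let $\cY'\to\cY$ be a finite \'etale cover such that $\cY'(\C)\to Y$ extends to a covering $V'\to V$. (This condition is obviously necessary for $\cY'$ to extend to $\cX$.) The cover $\cY'$ lifts uniquely to each $n\cY$, and so defines a locally free algebra $\cA$ on $\Vh$. By the uniqueness of liftings to $nY$, the algebra $\cA$ and the direct image of $\cO_{V'}$ form a vector bundle on $\Vt$. By \ref{formal}, the graded $R$-algebra $M(\cA)$ is finite, and defines a finite $\cX$-scheme whose completion is given by $\cA$. This scheme is \'etale over some open neighbourhood $\cU$ of $\cY$.

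The complement $\cX\setminus\cU$ is both proper and affine over $\Z$, hence finite over $\Z$. At each of its points, the local ring of $\cX$ is either regular of dimension $2$ or a complete intersection of dimension $3$. For such a complement, the purity theorem \cite[X, 3.3 and 3.4]{SGA2} asserts that every finite \'etale cover of $\cU$ extends to $\cX$. This proves 2).

Under the hypothesis of 3), the gradient flow of $|s|^2$ shows that $V$ has the homotopy type of a tubular neighbourhood of $Y$. So every covering of $Y$ extends to $V$, and 3) follows from 2). \qed

\subsection{Proof of Corollary \ref{dens}}
Choose a metric of positive curvature on $\cL$. Scale it so that a finite set of homogeneous generators of positive degree of $\bigoplus\Gamma(\cX,\cL^{\otimes k})$ over $\Gamma(\cX,\cO_\cX)$ have sup norms $<1$. Then the restriction of $(\cL,|.|)$ to every flat divisor $\cY$ of a section is arithmetically ample.

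For $s\in\Gamma(\cX,\cL)_\R$, let $\mu(s):=\min_{\cX(\C)}(|s|+|\nabla s|)$, where $\nabla$ is the Chern connection. The function $\mu$ is continuous and homogeneous of degree $1$. By Bertini's theorem, its zero set has measure zero. Therefore the lattice points where $\mu<1$ have density zero in the balls of $\Gamma(\cX,\cL)_\R$.

If $\mu(s)\geq1$, the complex divisor of $s$ is smooth. At a critical point of $|s|$ outside this divisor, we have $\nabla s=0$, and so $|s|\geq1$. Theorem \ref{lef}, 3), applies. \qed

\subsection{Proof of Corollary \ref{plane}}
The scheme $\cY$ is flat with smooth generic fibre. Choose $\lambda>1$ such that the gradients of the forms $F^\sigma$ have norm $>\lambda d$ on the unit sphere. Equip $\cO(d)$ with the Fubini--Study metric divided by $\lambda$, so that a form $G$ has norm $\lambda^{-1}|G(x)|$ at a unit vector $x$. The monomials show that this metric is arithmetically ample on $\cY$.

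At a critical point of the norm of $F^\sigma$ off its divisor, represented by a unit vector $x$, we have $\partial_iF^\sigma(x)=d\,F^\sigma(x)\,\overline x_i$ for each $i$. Hence $|F^\sigma(x)|>\lambda$, and the critical value exceeds $1$. By Theorem \ref{lef}, 3), we get $\pi_1(\cY)\simeq\pi_1(\PP^2_{\cO_K})\simeq\pi_1(\Spec\cO_K)$. For $K=\Q$, this group is trivial by Minkowski's theorem. \qed

\section{Examples and complements}\label{examples}

\subsection{Borel's theorem for vector bundles}\label{bidisc}
Let $\cY$ be the line $X_0=0$ in $\PP^2_\Z$, so that $s=X_0$. Let $x:=X_1/X_0$ and $y:=X_2/X_0$, and let $\Delta_r$ be the closed bidisc $\max(|x|,|y|)\leq r$. For $\rho>r$, an integer $p\geq1$ and $t>0$, define a metric on $\cO(1)$ by
$$|s|^{-2}=\rho^{-2}\Big[\big(|x|^{2p}+|y|^{2p}\big)^{1/p}+t\big(1+|x|^2+|y|^2\big)\Big].$$
Off the origin it is smooth, with positive curvature. For $p$ large and $t$ small, the closure of $V:=\{|s|<1\}$ avoids $\Delta_r$. On $Y$, the sections $X_1$ and $X_2$ have norm at most $\rho$.

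If $r<1$, we may take $\rho<1$, and $\mathbf{PC_3}$ holds. Thus \emph{a holomorphic vector bundle on $\PP^2(\C)\setminus\Delta_r$, $r<1$, whose completion along the line at infinity has a model over $\Z$, coincides on $V$ with an algebraic vector bundle.}

\subsection{Sharpness}
Now let $r=1$ and $\rho=e^{\eps/2}$. Then $\mathbf{PC_1}$ and $\mathbf{PC_2}$ hold, and $\mathbf{PC_3}$ holds after multiplying the metric by $e^{-\eps}$. Let $w:=1/(xy)$.

(i) Glue the trivial line bundles on $\{|X_1|>|X_0|\}$ and $\{|X_2|>|X_0|\}$ by the unit $1-w$. This defines a line bundle on $\PP^2(\C)\setminus\Delta_1$ whose completion is defined over $\Z$. It is trivial on $Y$, so it would be trivial if it were algebraic. But it is not trivial on $3Y$, because the class of $w$ in $H^1(Y,\cO(-2))$ is not zero. So Theorem \ref{main}, 2), fails, and the bound $r<1$ in \ref{bidisc} is optimal.

(ii) Choose $\tau>0$ so small that $|w|<1$ on the compact set $T:=\overline V\cap\{|\log|y/x||\leq\tau\}$. Let $\chi$ be a smooth function of $\log|y/x|$, equal to $0$ below $-\tau/2$ and to $1$ above $\tau/2$. On $T$, replace the complex structure by its pull-back under $(x,y)\mapsto(x+\chi w^k,y)$. As $k\to\infty$, this map tends to the identity in the $C^\infty$ topology. So, for large $k$, we get a new complex structure on $V$. For this structure, the function $|s|$ still defines a metric of positive curvature on $\cO(Y)$, with the same metric on the normal bundle.

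The new completion along $Y$ is obtained by gluing the two standard charts through $(x,y)\mapsto(x+w^k,y)$. It is therefore defined over $\Z$. A formal function with polar part $x$ would be a pair of series $f_1$ and $f_2$ with leading term $x$, whose homogeneous components lie in $\C[x^{\pm1},y]$ and $\C[x,y^{\pm1}]$ respectively, such that $f_2(x,y)=f_1(x+w^k,y)$. In degree $-2k$, this would put $x^{-k}y^{-k}$ in $\C[x^{\pm1},y]+\C[x,y^{\pm1}]$. So no such function exists.

On the other hand, let $X$ be a smooth projective surface containing a smooth rational curve $Y$ with $Y^2=1$. Then $H^1(X,\cO(-Y))=0$, so $H^1(X,\cO)=0$, and all sections of the normal bundle of $Y$ lift to $X$. So Theorem \ref{main}, 1), fails for the surface just constructed.

\subsection{A converse}
Let $\cX$ be projective and flat over $\Z$, with an ample Cartier divisor $\cY$ as in \ref{defs}, (1). The set $\Sigma$ of points where $\cX(\C)$ is not a smooth surface avoids $Y$, so it is finite. For $k$ large, choose sections $t_i$ of $\cO(kY)$ whose common zero set is $\Sigma$ and which embed its complement. Off $\Sigma$, define a metric by
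$$|s|:=\lambda^{-1}\Big(\sum_i|t_i/s^k|^2\Big)^{-1/2k}.$$
Then $V:=\{|s|<1\}$ satisfies $\mathbf{PC_1}$ and $\mathbf{PC_2}$, and $\mathbf{PC_3}$ holds for $\lambda$ large. Thus \emph{a formal scheme $\Vh$ as in \ref{defs}, (1), is the completion of a projective flat $\Z$-scheme along an ample divisor if and only if it is the formal part of a pseudoconcave formal-analytic arithmetic threefold.}

\subsection{The archimedean condition in Corollary \ref{plane}}
Some condition at infinity is necessary. Let $A$ be an elliptic curve with complex multiplication, and let $p$ be a prime that splits in its field of multiplications and does not divide the conductor. Over a large number field $K$, the curve $A$ has good reduction everywhere and rational $p$-torsion. At a place above $p$, the kernel of reduction on $A[p]$ is one of the two eigenlines for the complex multiplication. Any third subgroup $H$ of order $p$ therefore defines a finite \'etale isogeny $A\to A/H$ over $\cO_K$. After enlarging $K$, the quotient is a plane cubic over $\cO_K$, and its fundamental group does not inject into $\pi_1(\Spec\cO_K)$.

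\end{document}
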